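\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\bf Time-periodic blow-up and the failure of eventual smoothness in a Keller--Segel system with logistic degradation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\noindent{\bf Abstract.}
Global weak solutions of the fully parabolic Keller--Segel system with logistic source are known to become smooth after some time in dimensions three and four, provided that the growth rate is small. We show that eventual smoothness is not a general property of this system. In five-dimensional balls, for each sufficiently weak quadratic damping, there is a growth rate for which the system has a time-periodic weak solution that starts from smooth positive data and blows up in every period. This solution is a limit of classical periodic solutions. The same phenomenon occurs in dimensions three and four for a range of subquadratic damping exponents. The proof follows a global Hopf branch and shows that it can only end in a singularity. A main ingredient is a universal bound for radial entire solutions of the system without growth.
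\end{quote}

\section{Introduction}

The model of Keller and Segel \cite{KS} describes cells that move towards a chemical which they secrete. When birth and death are included, the cell density $u$ and the signal concentration $v$ satisfy
\begin{equation}\label{sys}
\left\{\begin{aligned}
&u_t=\Delta u-\chi\nabla\cdot(u\nabla v)+\lambda u-\mu u^\alpha,&&x\in\Omega,\ t>0,\\
&v_t=\Delta v-v+u,&&x\in\Omega,\ t>0,\\
&\partial_\nu u=\partial_\nu v=0,&&x\in\partial\Omega,\ t>0,
\end{aligned}\right.
\end{equation}
in a smoothly bounded domain $\Omega\subset\R^N$. If $\lambda=\mu=0$ and $N\ge3$, radial solutions can blow up in finite time \cite{W13}. For the standard exponent $\alpha=2$, solutions are global and bounded when $N=2$ \cite{Os}, and also in higher dimensions when $\mu$ is large \cite{W10,J}. For small $\mu$, very large densities can emerge \cite{W17}, and blow-up has been shown for parabolic--elliptic simplifications \cite{Fu,LWZ}.

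For $\alpha=2$ and any $\mu>0$ there are global weak solutions \cite{L,ZL}. Lankeit \cite{L} proved that in three-dimensional convex domains they become classical after a waiting time, provided that $\lambda$ lies below a threshold depending on the other parameters. Tang, Zheng and Ke \cite{TZK} recently obtained the same conclusion in dimension four, together with sharp large time asymptotics. For subquadratic damping, see \cite{VW} and the references in \cite{TZK}. In these results the smallness of $\lambda$ forces the total mass to become small. They leave open what happens when the population stays large:

\medskip\noindent{\bf (Q)} \emph{Are singularities in \eqref{sys} always transient, or can a solution with smooth initial data return to blow-up forever?}

\medskip\noindent{\bf Main results.} We show that blow-up can recur periodically. Let $B_R$ denote the ball of radius $R$ about the origin.

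\begin{theorem}\label{T1}
Let $N=5$, $\alpha=2$ and $\chi>0$, and let $\Omega=B_R$, where $R>0$ lies outside a certain countable set. Then there is $\mu_0>0$ such that for every $\mu\in(0,\mu_0)$ one can find $\lambda>0$, $T>0$ and a radial global weak solution $(u,v)$ of \eqref{sys} with the following properties.
\begin{enumerate}
\item[(1)] The solution is $T$-periodic in time, and $u(\cdot,0)$ and $v(\cdot,0)$ are smooth and positive in $\overline\Omega$.
\item[(2)] There are $t_0>0$ and $T_1\in(0,T-t_0]$ such that, for every integer $j$, the solution is classical in $\overline\Omega\times(jT-t_0,jT+T_1)$ and
\[
\limsup_{t\nearrow jT+T_1}\|u(\cdot,t)\|_{L^\infty(\Omega)}=\infty .
\]
\item[(3)] The solution is classical in $(\overline\Omega\setminus\{0\})\times\R$, and $|x|^2u+|x||\nabla v|$ is bounded.
\item[(4)] It is the limit, locally uniformly in $(\overline\Omega\setminus\{0\})\times\R$, of positive classical time-periodic solutions of \eqref{sys} with growth rates $\lambda_n\to\lambda$. Their initial data converge in $C^2(\overline\Omega)$.
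\end{enumerate}
In particular, $(u,v)$ is not eventually smooth.
\end{theorem}

With subquadratic damping the phenomenon also occurs in lower dimensions.

\begin{theorem}\label{T2}
The conclusion of Theorem \ref{T1} holds in each of the cases
\[
N=3,\ \alpha\in(\tfrac54,\tfrac32);\qquad N=4,\ \alpha\in(\tfrac32,2);\qquad N=5,\ \alpha\in(\tfrac74,2),
\]
with the possible exception of isolated values of $\alpha$. There are no exceptional values near the right endpoints of these intervals.
\end{theorem}

\begin{remark}
(i) By (4), the solution satisfies the mass identity and the free energy inequality. The recurrence of blow-up is therefore not an artefact of a generous solution concept.

(ii) As $\mu\to0$, the carrying capacity $\lambda/\mu$ stays between two positive constants, and $t_0\ge c/\mu$. Thus arbitrarily long regular phases may be followed by a new singularity.

(iii) Adding dummy variables gives the same behaviour for $\alpha=2$ in every dimension $N\ge6$, in cylinders $B_R\times\Omega'$ with $B_R\subset\R^5$.
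\end{remark}

\begin{remark}
The results have two limitations. First, the case $\alpha=2$ with $N\in\{3,4\}$ remains open, because our proof needs $|x|^{-2\alpha}$ to be integrable near the origin. Second, $\lambda$ is selected by the construction. We do not claim that the regularization of \cite{L}, applied with this fixed $\lambda$, selects our continuation beyond $T_1$.
\end{remark}

\noindent{\bf Mathematical challenges.} For scalar supercritical equations, Fila and Pol\'a\v cik \cite{FP} and Fila, Matano and Pol\'a\v cik \cite{FMP} found singular connections between equilibria, and Mizoguchi \cite{Mi} constructed solutions that blow up more than once. These works rely on comparison and intersection numbers, which \eqref{sys} lacks. Moreover, the equations there are gradient flows and have no periodic orbits. Here we need a mechanism that rebuilds the singularity after each collapse, and we have to follow the solution through blow-up without knowing its profile.

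\medskip\noindent{\bf Main ideas and plan of the paper.} We take $\lambda$ and $\mu$ small and comparable. Then the free energy drives a fast relaxation, while the total mass drifts slowly. Section 2 introduces these two quantities and some abstract tools.

In Section 3 we prove a universal bound for radial entire solutions of the system without growth. It rests on a weighted free energy, written in terms of the accumulated mass. The control of this energy by its dissipation is in the spirit of \cite{W13}. The bound is what keeps the damping perturbative on all spatial scales.

In Section 4 we show that the steady states without growth spiral around a singular steady state, and that the drift of mass is monotone along the spiral. Such spirals go back to Joseph and Lundgren \cite{JL}, and we use matched asymptotics as in \cite{BN}. Singular radial steady states of the Keller--Segel system were constructed in \cite{BCF}.

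In Section 5 we show that a fold of the spiral produces a Hopf bifurcation, as in the theory of canard cycles \cite{KSz}. Along the global branch of periodic orbits, the mass and the energy are trapped in a small curvilinear triangle. The growth rate and the period stay bounded, and the branch cannot return to an equilibrium. Hence the density is unbounded along the branch, and a limit gives the desired solution.

\medskip\noindent{\bf Notations.} We write $r=|x|$, $D=r\partial_r$, $d=N-2$ and $k=N-2\alpha$. Positive constants $c$ and $C$ may change from line to line.

\section{Preliminaries}

Multiplying $u$ and $v$ by $\chi$, we may assume $\chi=1$. We write $\lambda=\mu\kappa$, and we keep this notation when $\mu=0$. Throughout, $N\in\{3,4,5\}$ and
\begin{equation}\label{range}
\alpha\le2,\qquad 0<k<\tfrac d2 .
\end{equation}
This covers all cases in Theorems \ref{T1} and \ref{T2}.

\begin{defi}\label{weak}
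A nonnegative pair $(u,v)$, of class $C^1$ in $x$ away from the origin, is a global weak solution of \eqref{sys} if $u^\alpha$, $v$, $\nabla v$ and the flux $\nabla u-u\nabla v$ belong to $L^1_{loc}(\overline\Omega\times[0,\infty))$, and if
\begin{align*}
-\int_0^\infty\!\!\int_\Omega u\varphi_t-\int_\Omega u(\cdot,0)\varphi(\cdot,0)&=\int_0^\infty\!\!\int_\Omega\big\{-(\nabla u-u\nabla v)\cdot\nabla\varphi+(\lambda u-\mu u^\alpha)\varphi\big\},\\
-\int_0^\infty\!\!\int_\Omega v\varphi_t-\int_\Omega v(\cdot,0)\varphi(\cdot,0)&=\int_0^\infty\!\!\int_\Omega\big\{-\nabla v\cdot\nabla\varphi+(u-v)\varphi\big\}
\end{align*}
for all $\varphi\in C_c^\infty(\overline\Omega\times[0,\infty))$.
\end{defi}

Our solutions satisfy $|\nabla u|+u|\nabla v|\le Cr^{-3}$. For $N\ge4$ both parts of the flux are therefore integrable, so the solution in Theorem \ref{T1} is a weak solution exactly as defined in \cite{L,TZK}.

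For a radial pair $U=(u,v)$ with $u\ge0$ we set
\begin{gather*}
m=\int_\Omega u,\qquad E=\int_\Omega\Big(u\ln u-u-uv+\tfrac12|\nabla v|^2+\tfrac12v^2\Big),\\
\cD=\int_\Omega(\Delta v-v+u)^2+\int_{\{u>0\}}\frac{|\nabla u-u\nabla v|^2}{u},\qquad Q=\sup_r\,(r^2u+r|v_r|),\\
G=\int_\Omega(\kappa u-u^\alpha),\qquad H=\int_\Omega(\kappa u-u^\alpha)(\ln u-v).
\end{gather*}
Along positive classical solutions,
\begin{equation}\label{mE}
m'=\mu G,\qquad E'=-\cD+\mu H .
\end{equation}
We call $U$ \emph{stationary} if $\cD(U)=0$. In that case, unless $u\equiv0$, the function $w=\ln u-v$ is constant and $H=wG$.

With $z=-v_r$, $J=u_r+uz$ and $M=\int_0^ru\rho^{N-1}d\rho$, radial solutions satisfy
\begin{equation}\label{rad}
\begin{gathered}
M_t=r^{N-1}J+\mu\int_0^r(\kappa u-u^\alpha)\rho^{N-1}d\rho,\qquad r^{N-1}J=M_{rr}-\tfrac{N-1}rM_r+zM_r,\\
z_t=z_{rr}+\tfrac{N-1}rz_r-\tfrac{N-1}{r^2}z-z-u_r .
\end{gathered}
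\end{equation}
The rescaling $(u,z)\mapsto(\delta^2u(\delta r,\delta^2t),\,\delta z(\delta r,\delta^2t))$ preserves $Q$. It multiplies the terms $-z$ and $\mu\kappa u$ by $\delta^2$, and the term $\mu u^\alpha$ by $\delta^{4-2\alpha}$. By local parabolic estimates, a bound on $Q$ therefore gives scale-invariant $C^{2+\theta,1+\theta/2}$ bounds for $u$ and $z$ away from the origin.

For $L>0$, let $\cP_L$ be the class of radial classical time-periodic solutions, constants included, with $u\ge0$, $0\le\mu\le1$, $|\kappa|\le L$ and $Q\le L$ at all times. Let $\cK_L$ be the closure in $C^2_{loc}((0,R])$ of the set of their values.

\begin{lemma}\label{comp}
The set $\cK_L$ is compact. On it, $m$, $E$, $G$ and $H$ are continuous, and $\cD$ is lower semicontinuous.
\end{lemma}
\begin{proof}
Periodicity and the second equation give $v\ge0$ and $\int_\Omega v\le\max_tm\le C$. Hence $0\le v\le C(1+|\ln r|)$, and compactness follows from the local estimates. Since $2\alpha<N$, the other claims follow from dominated convergence and Fatou's lemma.
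\end{proof}

Let $X$ be the space of radial pairs in $W^{1,6}(\Omega)\times W^{2,6}(\Omega)$ with $\partial_\nu v=0$. We replace $u^\alpha$ by $|u|^\alpha$. Then \eqref{sys} is a semilinear evolution equation in $L^6\times W^{1,6}$ whose linear part is sectorial with compact resolvent. Its nonlinearity is $C^1$ on $X$, bounded on bounded sets, and smooth where $u>0$. After rescaling time, we regard a $T$-periodic solution as a triple $(U,T,\kappa)\in C(\R/\mathbb Z;X)\times(0,\infty)\times\R$. Here $T$ need not be the minimal period.

We use two standard results for such equations. The first is the global Hopf bifurcation theorem of Alexander and Yorke \cite{AY}, in its form for parabolic equations \cite{Ize}; see also \cite{IV}.

\begin{lemma}\label{hopf}
Fix $\mu$. Suppose that along a smooth curve of equilibria a simple pair of eigenvalues $\pm2\pi i/T_H$ crosses the imaginary axis transversally at $(U_H,\kappa_H)$, and that there is no other imaginary eigenvalue. Then $(U_H,T_H,\kappa_H)$ lies in the closure $\mathcal Z$ of the set of nonconstant periodic triples. Its connected component in $\mathcal Z$ is either noncompact or contains another triple that is constant in time.
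\end{lemma}

The second is the centre manifold theorem with invariant foliations \cite{He,CHT}.

\begin{lemma}\label{cm}
Let $S\in X$ be a positive equilibrium for $\mu=0$ whose only imaginary eigenvalue is $0$. For $\mu$ near $0$ and $\kappa$ near a given value, there are a local centre manifold $W^c$, of class $C^3$ jointly with the parameters, a fixed bounded neighbourhood $\cW$ of $S$ in $X$, and a map $\pi:\cW\to W^c$, continuous jointly with the parameters, such that:
\begin{enumerate}
\item[(1)] $\pi$ is the identity on $W^c\cap\cW$, and it maps solution segments in $\cW$ to solution segments on $W^c$;
\item[(2)] solutions that stay in $\cW$ for all $t\in\R$ lie on $W^c$;
\item[(3)] $m\circ\pi=m$ when $\mu=0$.
\end{enumerate}
\end{lemma}

To obtain $\pi$, adjoin the parameters as variables and cut off the nonlinear remainder. Then project along the stable fibres onto the finite-dimensional centre-unstable manifold, and along the unstable fibres onto $W^c$. Conserved linear functionals are constant on fibres, which gives (3).

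\section{A priori estimates for radial solutions}

The following bound depends only on the dimension.

\begin{lemma}\label{univ}
There is $L_0=L_0(N)$ with the following property. Let $u\ge0$ and $z$ be smooth on $(0,\infty)\times\R$ with $\sup(r^2u+r|z|)<\infty$, and suppose that
\begin{equation}\label{ent}
M_t=r^{N-1}J,\qquad z_t=z_{rr}+\tfrac{N-1}rz_r-\tfrac{N-1}{r^2}z-u_r .
\end{equation}
Then $r^2u+r|z|\le L_0$.
\end{lemma}

\begin{proof}
All constants below depend only on $N$. Put
\[
\ell=1+\sup r^{2-N}M,\qquad B=3+\ell+\sup r|z| .
\]
Both numbers are invariant under rescaling and time shifts. On cylinders of radius $r/(4B)$, the equation for $u$ is one-dimensional with bounded rescaled coefficients. The local $L^1$--$L^\infty$ estimate then gives
\begin{equation}\label{usup}
r^2u\le C\ell B .
\end{equation}
So it suffices to bound $B$.

\emph{Step 1. A weighted energy.} Let $Z=r^{N-1}z$ and $P=M-Z$. Then $Z_t=-r^{N-1}(r^{1-N}P_r)_r$. Set
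\[
\phi=\min\{r,1/r\}^{N-1},\qquad\varepsilon=B^{-2},\qquad h(u)=\int_0^u\ln(\rho+\varepsilon)\,d\rho .
\]
With integrals taken over $r\in(0,\infty)$, define
\begin{gather*}
\cF=\int\Big\{\big(\tfrac12Z^2-MZ\big)r^{1-N}+h(u)r^{N-1}\Big\}\phi,\qquad Y=\int(Z^2+M^2)r^{-1-N}\phi,\\
I=\int\Big(P_r^2+\frac{P^2}{r^2}\Big)r^{1-N}\phi+\int\frac{J^2}{u+\varepsilon}r^{N-1}\phi .
\end{gather*}
The scale-invariant derivative bounds show that these integrals converge, and that no boundary terms arise below. We compute
\begin{equation}\label{Fp}
\cF'=-\int P_r(P\phi)_rr^{1-N}-\int\frac{J(J+\varepsilon z)}{u+\varepsilon}r^{N-1}\phi-\int J\ln(u+\varepsilon)\,r^{N-1}\phi' .
\end{equation}
With $f=P\sqrt\phi$, the first term equals
\[
-\int f_r^2r^{1-N}+\frac{(N-1)^2}4\int f^2r^{-1-N}.
\]
By Hardy's inequality $\int f_r^2r^{1-N}\ge\frac{N^2}4\int f^2r^{-1-N}$, this is at most $-c\int(P_r^2+P^2/r^2)r^{1-N}\phi$.

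Next, $\varepsilon z^2\le r^{-2}$, and $|\ln(u+\varepsilon)|\le C(1+|\ln r|)\ln B$ by \eqref{usup}. An integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{lin}
\int u(1+\ln^2r)r^{N-3}\phi\le C\int M(1+\ln^2r)r^{-3}\phi\le C\sqrt Y .
\end{equation}
Applying Young's inequality to the last two terms of \eqref{Fp}, we find
\begin{equation}\label{Fp2}
\cF'\le-cI+C(1+\sqrt Y)\ln^2B .
\end{equation}

\emph{Step 2. The dissipation controls $Y$.} We have the identity
\[
J=u_r+r^{1-N}zP_r+\tfrac12r^{2-2N}(Z^2)_r .
\]
Multiply it by $r^{N-2}\phi$ and integrate. Since $-(r^{-N}\phi)'\ge r^{-1-N}\phi$, we obtain
\[
\frac12\int Z^2r^{-1-N}\phi\le\int|J|r^{N-2}\phi+C\int ur^{N-3}\phi+\int|ZP_r|r^{-N}\phi .
\]
Young's inequality, \eqref{lin} and $M=Z+P$ yield $Y\le C(I+\sqrt Y+1)$, and hence $Y\le C(I+1)$. Thus \eqref{Fp2} becomes
\begin{equation}\label{Fp3}
\cF'\le-c(I+Y)+C\ln^4B .
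\end{equation}
Splitting the quadratic part of $\cF$ at $r=B^{2/3}$, we also get
\[
|\cF|\le CB^{4/3}Y+CB^2\int_{B^{2/3}}^\infty\frac{dr}{r^2}+C\ell\ln B\le CB^{4/3}(Y+1).
\]
Consequently $\cF'\le-cB^{-4/3}|\cF|+C\ln^4B$.

The function $\cF$ is bounded on $\R$. If $|\cF|$ exceeded a large multiple of $B^{4/3}\ln^4B$ at some time, the last inequality would make $\cF$ unbounded forward or backward in time. So this does not happen, and \eqref{Fp3} gives
\begin{equation}\label{K}
\int_{t-1}^t(I+Y)\le K:=CB^{4/3}\ln^4B\qquad\text{for all }t\in\R .
\end{equation}

\emph{Step 3. Pointwise bounds.} The function $q(t)=\int_1^2M\,dr$ satisfies $q\le C\sqrt Y$ and $|q'|\le C\sqrt{\ell I}$. By \eqref{K}, $M(1,t)^2\le q(t)^2\le C\sqrt\ell\,K$. This holds for every rescaling of the solution. Hence $\ell^2\le C\sqrt\ell\,K$, that is,
\[
\ell\le CB^{8/9}\ln^3B .
\]
On $[\frac12,2]$, the function $z$ solves a one-dimensional parabolic equation with smooth coefficients and source $-u_r$. For any $p>1$ this gives
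\[
|z(1,t)|\le C\|z\|_{L^2((\frac12,2)\times(t-1,t))}+C\sup_t\|u\|_{L^p(\frac12,2)} .
\]
Take $p=10/9$. By \eqref{K}, \eqref{usup} and interpolation, the right side is at most $C\sqrt K+C\ell B^{1/10}$. Using scale invariance again, we conclude that $B\le CB^{89/90}\ln^3B$. Thus $B\le C$.
\end{proof}

We next show that a singularity cannot disappear in a limit.

\begin{lemma}\label{reg}
Let $U_n\in\cP_L$ converge in $C^2_{loc}((0,R])$, locally uniformly in time, to $(u,v)$. If $u$ and $v_r$ are bounded on $(0,R]\times[-3,0]$, then $(U_n(0))$ is precompact in $X$.
\end{lemma}

\begin{proof}
Choose $r_0$ such that $r^2u+r|v_r|\le\frac12$ on $(0,r_0]\times[-3,0]$. Let $\rho_n(t)$ be the largest $r\le r_0$ at which $r^2u_n+r|z_n|\ge1$, or $0$ if there is none. Then $\bar\rho_n:=\sup_{[-3,0]}\rho_n\to0$. We claim that $\rho_n=0$ on $[-2,0]$ for large $n$.

If not, we use a doubling argument as in \cite{PQS}. Start from $t\in[-2,0]$ with $\rho_n(t)>0$. Whenever some $t'\in[t-\rho_n(t)^2/\bar\rho_n,t]$ has $\rho_n(t')>2\rho_n(t)$, replace $t$ by $t'$. This process stops, and it moves $t$ by at most $2\bar\rho_n$. Rescale by $\rho_n(t)$ about the final time and pass to a limit. We obtain functions $(\tilde u,\tilde z)$ on $(0,\infty)\times(-\infty,0]$ for which $r^2\tilde u+r|\tilde z|$ is at most $L$ everywhere, is at most $1$ for $r>2$, and equals $1$ at $(1,0)$.

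Let $b\ge1$ be smooth, with $b=L$ on $(0,2]$ and $b=1$ on $[3,\infty)$. By \eqref{rad},
\[
\tilde M_t\le\tilde M_{rr}-\frac{N-1-b(r)}r\tilde M_r,\qquad \tilde M\le Lr^{N-2}.
\]
For $\delta>0$, the corresponding stationary equation has an increasing solution $W$ that vanishes at $r=\delta$ and grows like $r^{N-1}$. For each $\eta>0$, the function $\tilde M-L\delta^{N-2}-\eta W$ is an ancient subsolution that is nonpositive at $r=\delta$ and for large $r$. It is bounded in between, so it is nonpositive. Letting $\eta\to0$ and then $\delta\to0$ gives $\tilde u=0$.

Now $\tilde z/r$ is an ancient caloric function in $\R^{N+2}\setminus\{0\}$ bounded by $L/r^2$. Comparison with $\pm\eta(1+r^{-N})$ gives $\tilde z=0$. This contradiction proves the claim.

Thus $r|z_n|\le1$ on $(0,r_0]\times[-2,0]$. By \eqref{rad}, the function $e^{-Lt}M_n/r^{N-1}$ is there a radial subsolution of the heat equation in $\R^{N+1}$, and it is bounded by $C/r$. Hence it is uniformly bounded on smaller cylinders. The local $L^1$--$L^\infty$ estimate then gives $u_n\le C/r$ for $t\in[-1,0]$. In particular $u_n$ is bounded in $L^p(\Omega)$ for all $p<N$. Parabolic smoothing bounds first $\nabla v_n$ in every $L^q(\Omega)$, then $u_n$ in $L^\infty(\Omega)$, and finally $U_n(0)$ in $C^{2+\theta}(\overline\Omega)$.
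\end{proof}

\section{Stationary solutions without growth}

A stationary state with $u>0$ has the form $u=e^y$, $v=y-w$, where
\begin{equation}\label{st}
\Delta y+e^y=y-w,\qquad y'(R)=0 .
\end{equation}
Writing $y=\ln(2d/r^2)+\zeta$, we obtain
\begin{equation}\label{zeta}
D^2\zeta+dD\zeta+2d(e^\zeta-1)=r^2\big(\zeta+\ln(2d/r^2)-w\big).
\end{equation}
The linearization of the left side at $\zeta=0$ has exponents $s$ and $\bar s$, where
\[
s=-\tfrac d2+i\omega,\qquad\omega=\tfrac12\sqrt{d(8-d)}>0 .
\]

Let $y_0$ be the radial solution of $\Delta y_0+e^{y_0}=0$ with $y_0(0)=0$. Then $a=r^2e^{y_0}$ and $b=-Dy_0$ satisfy
\begin{equation}\label{ab}
Da=a(2-b),\qquad Db=a-db .
\end{equation}
The function $a-2d\ln a+\frac12(b-2)^2$ has $D$-derivative $-d(b-2)^2$. So the orbit converges to the focus $(2d,2)$, and for some $c_0\in\mathbb C\setminus\{0\}$,
\begin{equation}\label{z0}
\zeta_0:=\ln\frac a{2d}=\re(c_0r^s)+O(r^{-d})\qquad\text{as }r\to\infty ,
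\end{equation}
with the corresponding formula for $D\zeta_0$. By \eqref{range}, the integral
\[
A(\alpha)=\int_0^\infty\big(a^\alpha-(2d)^\alpha\big)r^{k-1}dr
\]
converges. It will determine the drift of mass.

\begin{lemma}\label{A}
The zeros of $A$ in $(\frac{N+2}4,\frac N2)$ are isolated, and there are none near $\frac N2$. If $N=5$, then $A(2)<0$.
\end{lemma}

\begin{proof}
The function $A$ is analytic on this interval and tends to $-\infty$ as $\alpha\nearrow\frac N2$. This proves the first statement.

Let $N=5$ and $\alpha=2$. Put $p=a-6$, $\beta=b-2$ and $\langle f\rangle=\int_0^\infty f\,dr$. Then $D\beta=p-3\beta$ and $Dp=-a\beta$. Applying $\langle Df\rangle=-\langle f\rangle$ to $f=p$, $\beta$, $\beta^2$ and $p\beta$ gives
\begin{gather*}
\langle p\rangle=6\langle\beta\rangle+\langle p\beta\rangle,\qquad\langle p\rangle=2\langle\beta\rangle,\\
\langle p\beta\rangle=\tfrac52\langle\beta^2\rangle,\qquad\langle p^2\rangle=2\langle p\beta\rangle+\langle a\beta^2\rangle .
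\end{gather*}
Hence $\langle p\rangle=-\frac54\langle\beta^2\rangle$ and
\[
A(2)=\langle p^2\rangle+12\langle p\rangle=\langle(a-10)\beta^2\rangle .
\]
It remains to show that $a<10$. Since $y_0$ decreases, $q=a/b$ is at most $5$. The function $g=q+\frac23b-5$ tends to $0$ as $r\to0$, and \eqref{ab} gives $Dg+qg=b(\frac q3-2)<0$. So $g<0$, and $a<b(5-\frac23b)\le\frac{75}8$.
\end{proof}

From now on we assume $A(\alpha)\ne0$. Variation of constants from $r=0$, with a kernel of size $(\rho/r)^{d/2}$, shows that \eqref{zeta} has exactly one solution $\zeta_*$ with $(\zeta_*,D\zeta_*)\to0$ as $r\to0$. It is analytic in $w$ and satisfies $\zeta_*=O(r^2|\ln r|)$. Let $y_*(r;w)$ be the corresponding singular solution of the equation in \eqref{st}.

\begin{lemma}\label{sing}
For every $R>0$ outside a countable set there is $w_\infty$ such that $y_*'(R;w_\infty)=0$ and $\partial_wy_*'(R;w_\infty)\ne0$.
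\end{lemma}

\begin{proof}
For $\gamma>1$ let $w=\ln\gamma-\gamma$, and write $y_*=\ln\gamma+V(\sqrt\gamma\,r)$. Then
\[
\Delta V+e^V-1-V/\gamma=0 ,
\]
and $V$ depends analytically on $1/\gamma$ up to $1/\gamma=0$. The quantity $\frac12V'^2+e^V-V-V^2/(2\gamma)$ is nonincreasing. So for $\gamma\ge\gamma_0$ large, $V$ stays in a fixed compact interval for $r\ge1$, and on this interval $(e^V-1-V/\gamma)/V\ge c$. By Sturm's theorem $V$ oscillates.

Hence $V'$ has infinitely many zeros, and all of them are simple. The $i$-th zero $R_i(\gamma)$ of $y_*'$ is thus analytic in $\gamma\ge\gamma_0$ and tends to $0$ as $\gamma\to\infty$. Also $R_i(\gamma_0)\to\infty$ as $i\to\infty$. So every $R>0$ is a value of some $R_i$. We exclude the countably many critical values of these functions.
\end{proof}

Fix such $R$ and $w_\infty$, and let $S_\infty$ be the resulting singular stationary state. Denote its mass and energy by $m_\infty$ and $E_\infty$, and put $\kappa_\infty=m_\infty^{-1}\int_\Omega e^{\alpha y_*}$.

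\begin{lemma}\label{spiral}
For large $\sigma$ there is exactly one $w=w(\sigma)$ near $w_\infty$ for which the regular solution with $y(0)=2\sigma$ satisfies $y'(R)=0$, and this zero is simple. The resulting stationary states $S_\sigma=(u_\sigma,v_\sigma)$ have $Q(S_\sigma)\le C$ and converge to $S_\infty$ away from the origin. Their masses $m(\sigma)$ and the numbers $\kappa(\sigma)=m(\sigma)^{-1}\int_\Omega u_\sigma^\alpha$ satisfy
\begin{equation}\label{exp}
\begin{aligned}
m(\sigma)&=m_\infty+\re(c_me^{s\sigma})+o(e^{-d\sigma/2}),\\
w(\sigma)&=w_\infty+\re(c_we^{s\sigma})+o(e^{-d\sigma/2}),\\
\kappa(\sigma)&=\kappa_\infty+cA(\alpha)e^{-k\sigma}+o(e^{-k\sigma}),
\end{aligned}
\end{equation}
where $c>0$ and $\im(c_w\bar c_m)>0$. These expansions may be differentiated.
\end{lemma}

\begin{proof}
Let $\zeta$ correspond to the regular solution with $y(0)=2\sigma$. By continuous dependence, $\zeta(re^{-\sigma})\to\zeta_0(r)$ in $C^1_{loc}$ as $\sigma\to\infty$, uniformly for $w$ near $w_\infty$. The linearization of \eqref{zeta} at $\zeta_*$ has a solution $\varphi\sim r^s$ as $r\to0$. Its propagator from $\rho$ to $r$ is bounded by $C(\rho/r)^{d/2}$ for $\rho\le r\le R$. Put
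\[
\Xi=\zeta-\zeta_*-\re(c_0e^{s\sigma}\varphi).
\]
Fix a large $\Lambda$. By \eqref{z0}, $|\Xi|+|D\Xi|\le C\Lambda^{-d}$ at $r=\Lambda e^{-\sigma}$ when $\sigma$ is large. As long as $|\Xi|\le(re^\sigma)^{-d/2}$, the nonlinear remainder is $O((re^\sigma)^{-d})$. Variation of constants and a continuity argument therefore give
\begin{equation}\label{Xi}
|\Xi|+|D\Xi|\le C\Lambda^{-d/2}(re^\sigma)^{-d/2}\qquad\text{for }\Lambda e^{-\sigma}\le r\le R,
\end{equation}
with $C$ independent of $\Lambda$.

The same argument applies for complex $w$ near $w_\infty$ and small $|\im\sigma|$. Indeed, flowing the bounded orbit of \eqref{ab} for a short imaginary time extends $\zeta_0$ and \eqref{z0} to a sector. One then replaces the real part in $\Xi$ by its holomorphic extension. So Cauchy's estimates allow us to differentiate all expansions obtained below.

By \eqref{Xi},
\[
y'(R)=y_*'(R;w)+\re\big(c_0e^{s\sigma}\varphi'(R)\big)+o(e^{-d\sigma/2}).
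\]
Lemma \ref{sing} now gives $w(\sigma)$ and its expansion, with $c_w=-c_0\varphi'(R)/\partial_wy_*'(R)$. The bound on $Q$ and the convergence to $S_\infty$ also follow from \eqref{Xi}.

Let $\psi=c_0\varphi+c_w\partial_wy_*$. Since $m=\int_\Omega y-w|\Omega|$, integrating \eqref{Xi} gives the expansion of $m$, with $c_m=\int_\Omega\psi-c_w|\Omega|$. The function $\psi$ satisfies $\Delta\psi+(e^{y_*}-1)\psi=-c_w$ and $\psi'(R)=0$. Multiply by $\bar\psi$, integrate and take imaginary parts. Only the origin contributes a boundary term, and we find
\[
\im(c_w\bar c_m)=|\mathbb S^{N-1}|\lim_{r\to0}r^{N-1}\im(\bar\psi\psi')=|\mathbb S^{N-1}|\,|c_0|^2\omega>0 .
\]

Finally, $|e^{\alpha\zeta}-e^{\alpha\zeta_*}|\le C\min\{1,(re^\sigma)^{-d/2}\}$ and $k<d/2$. After rescaling, dominated convergence shows that
\[
e^{k\sigma}\int_\Omega(e^{\alpha y}-e^{\alpha y_*})\to|\mathbb S^{N-1}|A(\alpha).
\]
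The variations of $w$ and $m$ are $O(e^{-d\sigma/2})=o(e^{-k\sigma})$, so the expansion of $\kappa$ follows.
\end{proof}

A dot denotes differentiation in $\sigma$. We call the zeros of $\dot m$ \emph{folds}, and the arcs between consecutive folds \emph{branches}. By \eqref{exp}, for large $\sigma$ the folds are nondegenerate maxima and minima that alternate around $m_\infty$. The mass range of each branch contains that of the next. Moreover, $\dot\kappa\neq0$.

\begin{corollary}\label{order}
For large $\sigma$, the following hold.
\begin{enumerate}
\item[(1)] Consider the two branches that meet at a fold. At equal mass, $w$ is smaller on the later branch if the fold is a maximum, and larger if it is a minimum.
\item[(2)] If $\sigma<\sigma'\le\infty$ and $m(\sigma)=m(\sigma')$, then $E(S_\sigma)<E(S_{\sigma'})$.
\end{enumerate}
\end{corollary}

\begin{proof}
At a maximum, $sc_me^{s\sigma}$ is asymptotically a positive multiple of $i$. Since $\im(c_w/c_m)>0$, this gives $\dot w<0$. At a minimum the sign is reversed. In suitable linear coordinates the curve $(m,w)$ is $e^{s\sigma}(1+o(1))$, with strictly decreasing modulus. So it has no self-intersections, and (1) follows.

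Along the curve, $\dot E=w\dot m$. Integrating from a fold and using (1), we see that at equal mass the later of two adjacent branches has the larger energy. Since the mass ranges are nested, (2) follows by induction. The case $\sigma'=\infty$ follows by passing to the limit.
\end{proof}

Fix $L$ larger than $L_0$, $\kappa_\infty+1$ and $\sup_\sigma Q(S_\sigma)$, and write $\cK=\cK_L$.

\begin{lemma}\label{class}
There is a closed $L^1$-ball $\cO$ about $S_\infty$ such that every stationary state in $\cK\cap\cO$ is some $S_\sigma$, where $\sigma\le\infty$ is so large that the preceding statements apply.
\end{lemma}

\begin{proof}
For a stationary state in $\cK$ with $u>0$, the pair $(r^2u,-Dy)$ is bounded. It solves \eqref{ab} up to a term that vanishes as $r\to0$. The bounded entire orbits of \eqref{ab} in $\{a\ge0\}$ are the saddle $(0,0)$, the sink $(2d,2)$ and the orbit of $y_0$ joining them.

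If the limit set as $r\to0$ contains the sink, then by stability the pair converges to it, and $y=y_*$. Otherwise the limit set, being invariant, is the saddle. Then $u=O(r^{-\epsilon})$ for every $\epsilon>0$, and $y$ is regular.

Now let stationary states converge to $S_\infty$ in $L^1$, and hence in $\cK$. Then $w\to w_\infty$. The singular ones eventually equal $S_\infty$ by Lemma \ref{sing}. For the regular ones, $y(0)\ge w$ because $v\ge0$. No subsequence of $y(0)$ is bounded, since $S_\infty$ is singular. So $y(0)\to\infty$, and Lemma \ref{spiral} applies.
\end{proof}

\section{Recurrent blow-up}

\subsection{Confinement of periodic solutions}

\begin{lemma}\label{int}
There is $\eta_0>0$ with the following property. Let $\mu\le\eta_0$, and let $U\in\cP_L$ satisfy $U(t)\in\cO$ and $|(m,E)-(m_\infty,E_\infty)|\le\eta_0$ for all $t$. Then $U(t)$ lies in the interior of $\cO$ and $Q(U(t))<L$ for all $t$.
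\end{lemma}

\begin{proof}
Otherwise there are solutions $U_n$ that satisfy the hypotheses with $\eta_0=1/n$ and violate the conclusion at $t=0$. By \eqref{mE}, the integral of $\cD(U_n)$ over any bounded interval tends to $0$. So every limit is stationary, with mass $m_\infty$ and energy $E_\infty$. It equals $S_\infty$ by Lemma \ref{class} and Corollary \ref{order}.

Hence $U_n(0)$ is interior to $\cO$ for large $n$, and we must have $Q(U_n(0))=L$. Since $Q(S_\infty)<L$, the supremum is attained at radii $r_n\to0$. Rescale by $r_n$ and pass to a limit. The source term in \eqref{rad} disappears, because $\mu_n\to0$, $\alpha\le2$ and $2\alpha<N$. We obtain an entire solution of \eqref{ent} with $\sup(r^2u+r|z|)=L>L_0$, contrary to Lemma \ref{univ}.
\end{proof}

We give the rest of the argument for $A(\alpha)<0$, so that $\dot\kappa>0$. If $A(\alpha)>0$, replace $(m,w,G)$ by $(-m,-w,-G)$. This preserves \eqref{mE}, the relations $H=wG$ and $\dot E=w\dot m$, and Corollary \ref{order}, and it reduces the argument to the case considered.

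Choose consecutive folds $\sigma_1<\sigma_2<\sigma_3<\sigma_4$, with $\sigma_2$ a maximum, and put $m_i=m(\sigma_i)$. Then $m_1<m_3<m_4<m_2$. Let $E_-(m)$ be the energy on the branch $[\sigma_1,\sigma_2]$, and $E_+(m)$ the energy on $[\sigma_2,\sigma_3]$. Their derivatives are the respective values of $w$. Extend both linearly to $C^1$ functions on $\R$, and set
\[
\cT_\eta=\big\{(m,E):\ m_3-\eta\le m\le m_2+\eta,\ \ E_-(m)-\eta\le E\le E_+(m)+\eta\big\}.
\]
The set $\cT_0$ is a curvilinear triangle with a cusp at $m=m_2$.

We take the folds so far out, and $\eta>0$ so small, that $S_{\sigma_2}$ is interior to $\cO$, $|\kappa(\sigma)-\kappa_\infty|<1$ for $\sigma\ge\sigma_1$, and $\cT_\eta$ lies within $\eta_0$ of $(m_\infty,E_\infty)$. By Corollary \ref{order}, the stationary states of $\cK\cap\cO$ with $(m,E)\in\cT_0$ have $\sigma\in(\sigma_1,\sigma_3]$. Decreasing $\eta$, we may assume that those with $(m,E)\in\cT_\eta$ have $\sigma\in(\sigma_1,\sigma_4)$, and that $E_-<E_+$ on $[m_3-\eta,m_2)$.

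We parametrize the growth rate by
\[
\kappa=\kappa(\sigma_*),\qquad|\sigma_*-\sigma_2|\le h,
\]
where $h$ is so small that $m(\sigma_*)>m_4$. Then
\begin{equation}\label{drift}
G(S_\sigma)=m(\sigma)\big(\kappa(\sigma_*)-\kappa(\sigma)\big)\quad\text{has the sign of }\sigma_*-\sigma .
\end{equation}
A solution $U\in\cP_L$ with such a $\kappa$ is called \emph{admissible} if $U(t)\in\cO$ and $(m,E)\in\cT_\eta$ for all $t$.

The following observation converts information on stationary states into monotonicity. Let $\cK'\subset\cK$ be compact, and let $\Psi$ be continuous on $\cK'$ and negative at its stationary states. Then $\Psi\le-c+C\cD$ on $\cK'$, because $\cD$ is lower semicontinuous. One may include $\sigma_*$ as a variable in the compact set. Together with \eqref{mE}, this gives the following for small $\mu>0$, as long as the solution lies in $\cK'$:
\begin{enumerate}
\item[(a)] If $\pm G>0$ at all stationary states of $\cK'$, then $(\pm m-C\mu E)'\ge c\mu$.
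\item[(b)] If $g\in C^1(\R)$ and $(w-g'(m))G<0$ at all stationary states of $\cK'$, then $(E-g(m))'<0$.
\end{enumerate}
Both hypotheses hold trivially if $\cK'$ contains no stationary state.

\begin{lemma}\label{conf}
Let $\epsilon\in(0,\eta)$. If $\mu>0$ is small, every admissible solution satisfies $(m,E)\in\cT_\epsilon$ for all $t$.
\end{lemma}

\begin{proof}
We treat the four sides in turn, considering only states in $\cK\cap\cO$ with $(m,E)\in\cT_\eta$.

No stationary state has $E\le E_-(m)-\epsilon$. By (b), the periodic function $E-E_-(m)$ cannot attain its minimum in this region.

Stationary states with $E\ge E_+(m)+\epsilon$ lie on the branch $(\sigma_3,\sigma_4)$. There $G<0$ by \eqref{drift}, and $w>E_+'(m)$ by Corollary \ref{order}. By (b), $E-E_+(m)$ cannot attain its maximum in this region.

Stationary states with $m\le m_3-\epsilon/2$ lie on the branch $(\sigma_1,\sigma_2)$ and have $G>0$. By (a), $m-C\mu E$ cannot attain its minimum in this region. Hence $m\ge m_3-\epsilon$ for small $\mu$.

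No stationary state has $m\ge m_2+\epsilon/2$, and the same argument gives $m\le m_2+\epsilon$.
\end{proof}

\subsection{Dynamics near the fold}

For $\mu=0$, the linearization at $S_{\sigma_2}=(u,v)$ is
\[
(\varphi,\psi)\mapsto\Big(\nabla\cdot\big(u\nabla(\varphi/u-\psi)\big),\ \Delta\psi-\psi+\varphi\Big).
\]
Its range lies in the subspace of zero mass. On this subspace it is self-adjoint for the inner product defined by $(-\nabla\cdot u\nabla)^{-1}$ in the first component and by $L^2$ in the second. So its spectrum is real.

An element of the kernel has $\varphi/u-\psi$ constant, and thus solves the linearization of \eqref{st}. By Lemma \ref{spiral}, the kernel is spanned by $\dot S_{\sigma_2}$, which has zero mass. Consequently $0$ is a double eigenvalue with a Jordan block, and the mass does not vanish on the generalized kernel.

Apply Lemma \ref{cm}. On $W^c$ we may use coordinates $(\xi,m)$ in which $S_\sigma$ has $\xi=\sigma$. The reduced system is
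\begin{equation}\label{plane}
\xi'=F,\qquad m'=\mu G,\qquad F=e(\xi,m)\big(m-m(\xi)\big)+O(\mu),
\end{equation}
with the error understood in $C^2$. The Jordan block gives $e\ne0$. For $\mu=0$, the flow between the two nearby equilibria of equal mass decreases the energy. By Corollary \ref{order} it moves towards smaller $\xi$, so $e>0$. At the fold, $F_\xi=0$, $F_m>0$ and $G_\xi=-m\dot\kappa<0$.

Shrinking $\cW$ and $h$, we may therefore assume the following for small $\mu$. The closure of $\pi(\cW)$ lies in a coordinate rectangle on which $(F,G)$ is a diffeomorphism and
\[
G_\xi<0,\qquad F_\xi G_m-F_mG_\xi>0 .
\]
System \eqref{plane} has exactly one equilibrium $U_{eq}$ in this rectangle, and $U_{eq}\to S_{\sigma_*}$ as $\mu\to0$. Its determinant is positive. Its trace is $-e\,\dot m(\sigma_*)+O(\mu)$, where the error is $C^1$ in $\sigma_*$. So for each fixed small $h$ and all small $\mu>0$, the trace vanishes at exactly one $\sigma_*$. This zero is simple and lies in $(\sigma_2-h,\sigma_2+h)$. It gives a Hopf point $(U_H,T_H,\kappa_H)$ as in Lemma \ref{hopf}.

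Define the arc
\[
\Sigma=\{G=0,\ F>0\}.
\]
On $\{G=0\}$ we have $G'=G_\xi F$, and $m$ increases with $F$. Hence the planar flow is transversal to $\Sigma$, and $m>m(U_{eq})$ on $\Sigma$. Moreover, along a nonconstant planar solution, every interior maximum of $m$ lies on $\Sigma$.

\begin{lemma}\label{near}
There is $\vartheta>0$ such that, for small $\mu>0$, every admissible solution satisfies
\[
\begin{aligned}
m(t)\ge m_2-4\vartheta\quad&\Longrightarrow\quad U(t)\in\cW,\\
m(t)\ge m_2-3\vartheta\quad&\Longrightarrow\quad|m(\pi U(t))-m(t)|\le\vartheta/4 .
\end{aligned}
\]
\end{lemma}

\begin{proof}
If the first implication failed for every $\vartheta$, there would be $\mu_n\to0$ and admissible $U_n$ with $U_n(0)\notin\cW$ and $\liminf m(U_n(0))\ge m_2$. By Lemma \ref{conf} and $|m'|\le C\mu$, the pair $(m,E)$ converges to the cusp of $\cT_0$, locally uniformly in time. By \eqref{mE}, every limit of $U_n$ is stationary, and hence equals $S_{\sigma_2}$. Lemma \ref{reg} gives $U_n(0)\to S_{\sigma_2}$ in $X$, a contradiction.

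If $m(t)\ge m_2-3\vartheta$ and $\mu$ is small, then $U\in\cW$ on $[t-1,t]$. So $U(t)$ lies in a fixed compact subset of $X$, and the second implication follows from Lemma \ref{cm}(3).
\end{proof}

We now fix $h$ so that $m(\sigma_*)\ge m_2-\vartheta/8$. Then $m(U_{eq})\ge m_2-\vartheta/4$ for small $\mu$. A time $t$ is called a \emph{crossing} of an admissible solution if
\[
m(t)>m_2-3\vartheta\quad\text{and}\quad\pi U(t)\in\Sigma .
\]
At a crossing we in fact have $m(t)\ge m_2-\vartheta/2$.

We shall use the following consequence of Lemma \ref{near}.

\medskip\noindent$(*)$ \emph{Let $U$ be admissible and $m(t_1)\ge m_2-3\vartheta$. Suppose that the planar solution through $\pi U(t_1)$ converges to $U_{eq}$ forward or backward in time, and stays in $\{m\ge m_2-\vartheta\}$ on the way. Then $U\equiv U_{eq}$.}

\medskip\noindent Indeed, $m(t)$ cannot reach $m_2-3\vartheta$ in that time direction. By periodicity, $U$ then stays in $\cW$ for all time. So it lies on $W^c$ and is constant.

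\begin{lemma}\label{period}
Fix a small $\mu>0$. The only constant admissible solution is $U_{eq}$. There is $C_\mu$ such that every nonconstant admissible solution has a crossing in each time interval of length $C_\mu$.
\end{lemma}

\begin{proof}
First consider a time interval on which $m\le m_2-\vartheta$. In this region no stationary state lies on the curve $E=\frac12(E_-+E_+)$. By (b), the solution can cross this curve only downwards. By \eqref{drift}, the stationary states above the curve have $G<0$, and those below have $G>0$. So the interval splits into at most two parts, and (a) applies on each. Its length is therefore at most $C/\mu$. In particular, constant admissible solutions lie in $\cW$ and equal $U_{eq}$.

Suppose now that there are nonconstant admissible solutions with arbitrarily long intervals free of crossings. Within distance $C/\mu$ of the midpoint of such an interval there is a time $t_1$ with $m(t_1)>m_2-\vartheta$. Consider the component of $\{t:m(t)>m_2-3\vartheta\}$ that contains $t_1$. If it were contained in our interval, then $m(\pi U)$ would have an interior maximum on it, by Lemma \ref{near}. By $(*)$, $\pi U$ avoids $U_{eq}$, so this maximum would be a crossing. Hence we obtain arbitrarily long planar trajectories $\pi U$ that avoid $\Sigma$.

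Along a subsequence, $\sigma_*$ converges and these trajectories converge to an entire bounded planar trajectory. By transversality, it avoids $\Sigma$. By the Poincar\'e--Bendixson theorem, its $\omega$-limit set is a periodic orbit or contains $U_{eq}$. Trajectories passing close to a periodic orbit cross $\Sigma$. So do trajectories passing close to an equilibrium with nonreal eigenvalues.

Thus $U_{eq}$ has real eigenvalues. Since the determinant is positive, it is a hyperbolic sink or source, and this persists for nearby $\sigma_*$. The approximating trajectories then enter a small neighbourhood in which $(*)$ applies. This is a contradiction.
\end{proof}

\begin{lemma}\label{ends}
If $\mu>0$ is small and $|\sigma_*-\sigma_2|=h$, then there is no nonconstant admissible solution.
\end{lemma}

\begin{proof}
For any $\epsilon>0$, the stationary states with $(m,E)\in\cT_\eta$ and $m\ge m(\sigma_*)+\epsilon$ all lie on the same side of $\sigma_*$. So $G$ has one sign on them. Applying (a) as in Lemma \ref{conf}, we get $\max_tm\le m(\sigma_*)+o(1)$ as $\mu\to0$.

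A nonconstant admissible solution has a crossing, by Lemma \ref{period}. At this time, $\pi U$ satisfies $G=0$ and $m(U_{eq})<m\le m(\sigma_*)+o(1)$. So its distance from $U_{eq}$ tends to $0$ with $\mu$.

Near $S_{\sigma_*}$ we have $|F_\xi|\ge c$, so $F$ and $\tilde m=m-m(U_{eq})$ are local coordinates. On the curve $F=0$,
\[
\frac{dG}{dm}=\frac{F_\xi G_m-F_mG_\xi}{F_\xi},
\]
which has the sign of $F_\xi$. Hence, in a neighbourhood independent of $\mu$,
\[
\operatorname{sgn}(F_\xi)\,(F^2+\tilde m^2)'\ge cF^2+c\mu\tilde m^2-C\mu|F||\tilde m|\ge c\mu(F^2+\tilde m^2).
\]
So the planar solution converges to $U_{eq}$ in one time direction while staying close to it. Now $(*)$ gives a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

By Lemma \ref{A}, it suffices to treat all $(N,\alpha)$ that satisfy \eqref{range} and $A(\alpha)\neq0$. Fix $\mu>0$ so small that the preceding lemmas apply. Let $\mathcal C$ be the component of $(U_H,T_H,\kappa_H)$ in $\mathcal Z$.

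\emph{Step 1. All solutions on $\mathcal C$ are admissible.} The admissible triples form a closed subset of $\mathcal Z$. We show that this subset is also open.

An admissible solution has $u>0$, by the strong maximum principle. If it is nonconstant, it satisfies all other defining inequalities strictly, by Lemmas \ref{int}, \ref{conf} and \ref{ends}.

If it is constant, it equals $U_{eq}$. Being a limit of nonconstant periodic triples, it has an eigenvalue in $(2\pi i/T)\mathbb Z$. So it is $(U_H,jT_H,\kappa_H)$ for some integer $j\ge1$, and again the inequalities are strict. This proves openness, and hence the claim.

\emph{Step 2. The period is bounded on $\mathcal C$.} For a nonconstant triple in $\mathcal C$, let $n$ be the number of crossings in $[0,T)$. Crossings are transversal, they stay away from the level $m=m_2-3\vartheta$, and $\pi U$ avoids $U_{eq}$. So $n$ is locally constant.

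Nonconstant triples close to $(U_H,jT_H,\kappa_H)$ lie on $W^c$. They wind around $U_{eq}$ exactly $j$ times, so they have $n=j$. If we put $n=j$ at these constant triples, then $n$ is locally constant on all of $\mathcal C$. Therefore $n\equiv1$.

It follows that $\mathcal C$ contains no second constant triple. By Lemma \ref{period}, $T\le C_\mu$ on the nonconstant part of $\mathcal C$.

\emph{Step 3. The density is unbounded on $\mathcal C$.} By Lemma \ref{hopf}, $\mathcal C$ is noncompact. Suppose that $u$ were uniformly bounded on $\mathcal C$. By parabolic regularity, the orbits would lie in a compact subset of $X$ and be equicontinuous in time. Since $\kappa$ and $T$ are bounded, noncompactness would force $T\to0$ along some sequence. The corresponding orbits would shrink to $U_{eq}$, and so lie on $W^c$. But the periods of nonconstant solutions of the smooth system \eqref{plane} are bounded below. This is a contradiction.

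Hence there are triples $(U_n,T_n,\kappa_n)\in\mathcal C$ with $\sup u_n\to\infty$.

\emph{Step 4. Passage to the limit.} Shift time so that $t=0$ is a crossing of $U_n$. Since $|m'|\le C\mu$, Lemma \ref{near} gives $U_n(t)\in\cW$ for $|t|\le t_0:=c/\mu$. We may assume $t_0\ge4$. As $u_n$ is unbounded, $T_n\ge2t_0$ for large $n$.

Along a subsequence, $T_n\to T\in(0,\infty)$ and $\kappa_n\to\kappa>0$. Moreover, $U_n$ converges away from the origin, locally uniformly in time, to a $T$-periodic pair $(u,v)$ with $Q\le L$. For $|t|<t_0$ the convergence holds in $C^2(\overline\Omega)$, and the limit is smooth and positive. With $\lambda=\mu\kappa$, this proves (1), (3) and (4).

The functions $u_n^\alpha$, $v_n$ and $\nabla v_n$ have integrable majorants. By \eqref{mE}, $\cD(U_n)$ is bounded in $L^1_{loc}(\R)$. So for every bounded time interval $I$,
\[
\int_I\int_{B_\rho}|\nabla u_n-u_n\nabla v_n|\le C\Big(\int_I\int_{B_\rho}u_n\Big)^{1/2}\le C\rho^{d/2}.
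\]
Thus the fluxes converge in $L^1_{loc}$, and $(u,v)$ is a global weak solution in the sense of Definition \ref{weak}.

If $u$ were bounded, then $v_r$ would be bounded too. Lemma \ref{reg}, applied at times where $u_n$ is maximal, would then contradict $\sup u_n\to\infty$. Therefore
\[
T_1=\sup\{t>0:\ u\text{ is bounded in }\Omega\times(0,t)\}
\]
lies in $[t_0,T-t_0]$, and the solution is classical for $-t_0<t<T_1$.

Finally, suppose that $u$ were bounded in $\Omega\times(0,T_1)$. Lemma \ref{reg} would bound $U_n(T_1)$ in $X$. Local existence theory would then bound $U_n$, and hence $u$, beyond $T_1$. This contradicts the definition of $T_1$. By periodicity, (2) follows. \qed

\end{document}
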